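\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\diff}{\,\mathrm{d}}
\newcommand{\convd}{\xrightarrow{\ \mathrm{d}\ }}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}

\title{Poisson and Cauchy Limit Laws in Mahler's Problem}
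\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the small values of integer linear forms at a random point of a nondegenerate analytic manifold. At the critical scale, we prove that they converge to a Poisson point process, and that the sum of their reciprocals has a spectrally positive stable limit of index one. On Mahler's curve, this determines the limit laws for the best approximation of zero by integer polynomials, and of a random real number by algebraic numbers of bounded degree.
\end{abstract}

\maketitle

\section{Introduction}

Mahler~\cite{Mahler} asked how small an integer polynomial $P$ of degree at most $n$ can be at a typical real number $s$, in terms of its height $H(P)$. Sprind\v{z}uk~\cite{Sprindzuk} proved that the critical exponent is $n$. Following work of Baker~\cite{Baker}, the exact threshold was found by Bernik~\cite{Bernik} and Beresnevich~\cite{Beresnevich}. In particular, the inequality
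\[
|P(s)|<H(P)^{-n}(\log H(P))^{-\eta}
\]
has infinitely many solutions for almost every $s$ if $\eta\le1$, and for almost no $s$ if $\eta>1$. The corresponding zero--one law holds on all nondegenerate manifolds. See~\cite{KM,BKM,Beresnevich2,BBKM}.

These theorems locate the critical scale, but they do not give the distribution of the solutions at that scale. For $n=1$, continued fractions lead to the classical Poisson and extreme value laws associated with Doeblin~\cite{Doeblin} and Galambos~\cite{Galambos}. We determine the distribution for every $n\ge2$, on every nondegenerate analytic manifold and for every absolutely continuous law of the point.

Our results comprise a Poisson limit for the small denominators, an exponential limit for the smallest one, and stable and Cauchy limits for sums of their reciprocals. All constants are explicit. We then apply the Poisson limit to integer polynomials and to approximation by algebraic numbers.

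\subsection{Small denominators on manifolds}\label{sec:setting}

Let $n\ge2$, let $U\subset\R^d$ be open and connected, and let $f=(f_1,\dots,f_n):U\to\R^n$ be real analytic. We assume throughout that $f$ is nondegenerate, meaning that $1,f_1,\dots,f_n$ are linearly independent over $\R$. We let $s$ be a random point of $U$ with an absolutely continuous law. Mahler's curve is the case $f(s)=(s,s^2,\dots,s^n)$.

For $v=(p,q)\in\Z\times\Z^n$, set
\[
F_v(s):=p+q\cdot f(s).
\]
We write $|\cdot|$ for the maximum norm and $\bS:=\{\theta\in\R^n:|\theta|=1\}$. Let $\sigma$ be the surface measure on $\bS$, so that $\mathrm{d}q=\varrho^{n-1}\diff\varrho\,\sigma(\mathrm{d}\theta)$ for $q=\varrho\theta$. We abbreviate
\[
\omega:=\sigma(\bS)=n2^n,\qquad \zeta:=\zeta(n+1),\qquad \zeta':=\zeta'(n+1),
\]
where the last two are values of Riemann's zeta function and its derivative. The small denominators up to height $e^T$ are recorded by the point process
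\begin{equation}\label{eq:defN}
\cN_T:=\sum_{\substack{v\text{ primitive}\\0<|q|\le e^T,\ F_v(s)>0}}\delta_{(T^{-1}\log|q|,\ T|q|^nF_v(s),\ q/|q|)}
\end{equation}
on $[0,1]\times[0,\infty)\times\bS$. The condition $F_v(s)>0$ selects one of the two vectors $\pm v$.

\subsection{The critical regime}

When the coefficients of the linear form have a joint density, Poisson and extreme value limits were obtained by Dolgopyat, Fayad and Liu~\cite{DFL} and by Bj\"orklund and Gorodnik~\cite{BG}. Their proofs use quantitative mixing or equidistribution of all orders. Gorodnik and Ouaggag~\cite{GO} treat intrinsic approximation on spheres by the same route.

Dolgopyat and Fayad~\cite[Question~24]{DF} asked whether their Poisson theorem for small denominators remains valid when the parameters lie on a submanifold, and pointed out that the mixing argument is then unavailable. Their theorem uses the multiplicative height. We settle the counterpart of their question for the standard height $|q|$, which is the height in Mahler's problem. The multiplicative version is not treated here. Solan and Wieser~\cite{SW} proved almost sure frequency laws for approximation on curves. To our knowledge, no Poisson or extreme value law was known on Mahler's curve for any $n\ge2$.

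For $n=1$, stable limits for sums of reciprocals of fractional parts are due to Borda, Fr\"uhwirth and Hauke~\cite{BFH}, who note that no limit law was known for the higher-dimensional analogues.

\subsection{Main results}

\subsubsection*{Poisson limit}
Theorem~\ref{thm:poisson} shows that $\cN_T$ converges to a Poisson point process with intensity measure
\begin{equation}\label{eq:nu}
\nu:=\zeta^{-1}\diff t\diff x\,\sigma(\mathrm{d}\theta),
\end{equation}
independently of $s$. With $\|\cdot\|$ denoting the distance to the nearest integer, it follows that
\[
\Prb\Big(T\min_{0<|q|\le e^T}|q|^n\|q\cdot f(s)\|>x\Big)\longrightarrow e^{-\omega x/\zeta},\qquad x\ge0.
\]
The limit does not depend on the manifold.

\subsubsection*{Stable and Cauchy limits}
Let $\langle y\rangle\in(-1/2,1/2]$ be the representative of $y$ modulo one, and set
\begin{equation}\label{eq:defS}
\cS_T:=\sum_{0<|q|\le e^T}\frac{1}{|q|^n\|q\cdot f(s)\|},\qquad
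\widetilde{\cS}_T:=\sum_{0<|q|\le e^T}\frac{\sgn(q_1)}{|q|^n\langle q\cdot f(s)\rangle}.
\end{equation}
Theorem~\ref{thm:stable} gives
\[
\frac{\cS_T}{2\omega T}-\frac{nT}{2}-\log T\convd Y+\log\frac{\omega}{2\zeta}+(n+1)\frac{\zeta'}{\zeta},
\]
where $Y$ is the spectrally positive stable variable of index one in~\eqref{eq:Y}. It also shows that $\widetilde{\cS}_T/(\pi\omega T)$ has a standard Cauchy limit.

\subsubsection*{Method}
We group the vectors into shells $e^{k-1}<|q|\le e^k$. Given $s$ to a precision slightly coarser than $e^{-(n+1)k}$, the conditional mean number of solutions in a shell is a lattice point count. Proposition~\ref{pro:local} evaluates it outside an exceptional set controlled by nondivergence. An upper bound for the unconditional mean then shows that the exceptional set carries few solutions. This decorrelates distant shells. For nearby shells, we exclude clusters in Lemma~\ref{lem:cluster} by Shah's equidistribution theorem~\cite{Shah}. No rate of equidistribution is needed.

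\subsection{Applications}

Let $s$ be a real random variable with a density. Theorem~\ref{thm:mahler} gives, as $Q\to\infty$,
\begin{align*}
\Prb\Big(\min_{H(P)\le Q}H(P)^n|P(s)|>\frac{x}{\log Q}\Big)&\longrightarrow\E\big[e^{-x\kappa_n(s)}\big],\\
\Prb\Big(\min_{H(\alpha)\le Q}H(\alpha)^{n+1}|s-\alpha|>\frac{x}{\log Q}\Big)&\longrightarrow\E\big[e^{-x\chi_n(s)}\big].
\end{align*}
The minima run over nonzero integer polynomials and over algebraic numbers of degree at most $n$. The rates are given in~\eqref{eq:rates}. The function $\chi_n$ is a multiple of Koleda's density of real algebraic numbers of degree $n$~\cite{Koleda}. Table~\ref{tab:summary} collects the limits.

\begin{table}[htbp]
\centering\small
\begin{tabular}{@{}lll@{}}
\toprule
Statistic & Limit & Theorem\\
\midrule
Small denominators $\cN_T$ & Poisson, intensity $\nu$ & \ref{thm:poisson}\\
Smallest denominator & exponential, rate $\omega/\zeta$ & \ref{thm:poisson}\\
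Sum $\cS_T$ & spectrally positive, index one & \ref{thm:stable}\\
Signed sum $\widetilde{\cS}_T$ & Cauchy & \ref{thm:stable}\\
Smallest polynomial value & mixed exponential, rate $\kappa_n(s)$ & \ref{thm:mahler}\\
Best algebraic approximation & mixed exponential, rate $\chi_n(s)$ & \ref{thm:mahler}\\
\bottomrule
\end{tabular}
\medskip
\caption{Limit laws at the critical scale. The last two rows concern Mahler's curve.}
\label{tab:summary}
\end{table}

\subsection{Organisation of the paper}
Section~\ref{sec:background} reduces the problem to curves and recalls the results on lattices that we use. Section~\ref{sec:local} contains the local estimates. The Poisson limit is proved in Section~\ref{sec:poisson} and the stable limits in Section~\ref{sec:stable}. Section~\ref{sec:mahler} deals with polynomials and algebraic numbers.

\subsection{Notation}
Limits are taken as $T\to\infty$ unless we say otherwise. Point measures carry the vague topology. We write $\E[X;A]:=\E[X\one_A]$ and $y_+:=\max\{y,0\}$, and $|J|$ for the Lebesgue measure of $J\subset\R$. A subset of $\bS$ is \emph{elementary} if it is a finite union of products of intervals, each product lying in a face of $\bS$. Implied constants and the positive constants $c,C$ may depend on $f$ and on fixed elementary sets and intervals, and may change between occurrences. They never depend on $T$, $k$ or $u$, and depend on $R$ only where we say so.

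\section{Background on curves, lattices and Poisson sums}\label{sec:background}

\subsection*{Reduction to curves}

Most of our work takes place under the following assumption.

\begin{itemize}
\item[(C)] The map $f$ is analytic and nondegenerate on an open interval containing $[0,1]$, its derivative has no zero in $[0,1]$, and $s$ is uniform on $[0,1]$.
\end{itemize}

The general case follows by a version of Sprind\v{z}uk's fibering argument.

\begin{lemma}[Reduction to curves]\label{lem:reduction}
Let $\Xi_T$ be Borel maps from $\R^n$ to a Polish space. Suppose that $\Xi_T(f(s))\convd\Xi$ whenever \textup{(C)} holds, with the same limit $\Xi$. Then, in the setting of Section~\ref{sec:setting},
\[
(s,\Xi_T(f(s)))\convd(s,\Xi),
\]
with $\Xi$ independent of $s$.
\end{lemma}

\begin{proof}
Call a law of $s$ admissible if $\Xi_T(f(s))\convd\Xi$. Mixtures and total variation limits of admissible laws are admissible. If $d=1$, the zeros of $f'$ are isolated. The uniform law on a compact interval avoiding them is admissible, by an affine change of parameter. Hence every absolutely continuous law is admissible.

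For general $d$, fix $y_0\in U$ and an open ball $U_0\subset U$ around it. By analyticity, there are $y_1,\dots,y_n\in U_0$ such that the vectors $(1,f(y_i))$, $0\le i\le n$, are linearly independent. Approximate the polygonal path through these points by a polynomial path. This gives a polynomial map $\gamma$ with $\gamma(0)=0$ such that, for all $y$ near $y_0$, the path $y+\gamma([0,1])$ lies in $U_0$ and the vectors $(1,f(y+\gamma(i/n)))$ are linearly independent. The curves $\tau\mapsto f(y+\gamma(\tau))$ are therefore nondegenerate.

Let $y$ have a density supported near $y_0$, and let $\tau$ be independent and uniform on $[0,\varepsilon]$. Conditioning on $y$ shows that the law of $y+\gamma(\tau)$ is admissible. As $\varepsilon\to0$, it tends in total variation to the law of $y$. Every absolutely continuous law on $U$ is a countable mixture of such local laws, and is therefore admissible. Applying this to the law of $s$ conditioned on Borel sets gives the joint convergence.
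\end{proof}

\subsection*{Nondivergence and equidistribution}

Assume (C). For $t\ge0$, define the unimodular lattice
\[
\Lambda_t(s):=\big\{(e^{nt}F_v(s),e^{-t}q):v=(p,q)\in\Z^{n+1}\big\}\subset\R\times\R^n.
\]
Let $\sys\Lambda$ be the smallest norm of a nonzero vector of $\Lambda$. We use two results on these lattices. The first is the case of equal side lengths of the cited theorem, made uniform on $[0,1]$ by compactness.

\begin{theorem}[Bernik, Kleinbock and Margulis, Theorem 1.4 in \cite{BKM}]\label{thm:bkm}
Under \textup{(C)}, there are $C>0$ and $\beta\in(0,1]$ with the following property. For $0<\delta\le1$, $K>0$ and $Q\ge1$, the probability that some $q\in\Z^n\setminus\{0\}$ satisfies
\[
\|q\cdot f(s)\|<\delta,\qquad|q\cdot f'(s)|<K,\qquad|q|<Q
\]
is at most $C\max\{\delta,\delta KQ^{n-1}\}^{\beta}$.
\end{theorem}

Taking $\delta=e^{-nt}/R$, $Q=e^t/R$ and $K=CQ$ gives the Kleinbock--Margulis estimate~\cite{KM}
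\begin{equation}\label{eq:nondiv}
\Prb(\sys\Lambda_t(s)<1/R)\le CR^{-\beta},\qquad t\ge0,\ R\ge1.
\end{equation}
If $Q<1$, the event in~\eqref{eq:nondiv} is empty.

\begin{theorem}[Shah, Theorem 1.2 in \cite{Shah}]\label{thm:shah}
Under \textup{(C)}, the law of $\Lambda_t(s)$ converges weakly, as $t\to\infty$, to the invariant probability measure on $\mathrm{SL}_{n+1}(\R)/\mathrm{SL}_{n+1}(\Z)$.
\end{theorem}

Since this applies to every subinterval, the pair $(s,\Lambda_t(s))$ converges to the product of Lebesgue measure and the invariant measure.

\subsection*{Lattice points}

For $G:\R^{n+1}\to[0,1]$, set $\osc_\varepsilon G(w):=\sup_{|w'-w|\le\varepsilon}|G(w')-G(w)|$. We call $G$ \emph{$A$-tame} if it vanishes outside $[-A,A]^{n+1}$ and $\int\osc_\varepsilon G\le A\varepsilon$ for $0<\varepsilon\le1$. We include a proof of the following standard estimate.

\begin{lemma}\label{lem:count}
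Let $A,R\ge2$, let $G$ be $A$-tame, and let $\Lambda$ be unimodular with $\sys\Lambda\ge1/R$. For every $\rho>0$,
\[
\Big|\sum_{w\in\Lambda\setminus\{0\}}G(w/\rho)-\rho^{n+1}\int G\Big|\le(AR)^{C}\rho^n,
\]
where $C$ depends only on $n$. The same holds for the sum over primitive vectors, with the main term divided by $\zeta$.
\end{lemma}

\begin{proof}
By Minkowski's second theorem, $\Lambda$ has a fundamental parallelepiped of diameter at most $\Delta$, where $1\le\Delta=O(R^n)$. If $\rho\ge\Delta$, compare each term with the integral over the corresponding translate of this parallelepiped. The total error is at most $A\Delta\rho^n+1$.

For any $\rho>0$, a packing argument shows that $\Lambda$ has $O((AR\rho)^{n+1})$ nonzero vectors of norm at most $A\rho$. If $\rho<\Delta$, both the sum and the main term are therefore $O((AR)^{n+1}\Delta\rho^n)$. This proves the first assertion. For the second, use M\"obius inversion and apply the first with $\rho/j$ for each $j\ge1$. The errors are summable because $n\ge2$.
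\end{proof}

\subsection*{Compensated Poisson sums}

Let $(\Gamma_i)_{i\ge1}$ be the points of a Poisson process of rate one on $(0,\infty)$. The limit in probability
\begin{equation}\label{eq:Y}
Y:=\lim_{z\to\infty}\Big(\sum_{\Gamma_i\le z}\Gamma_i^{-1}-\log z\Big)
\quad\text{satisfies}\quad
\E[e^{itY}]=e^{-\frac{\pi}{2}|t|+it(1-\gamma_E-\log|t|)}
\end{equation}
for $t\ne0$, where $\gamma_E$ is Euler's constant. Such series go back to LePage, Woodroofe and Zinn~\cite{LWZ}. For this normalisation, see Baeriswyl and Stufler~\cite[Lemma~5.5]{BS}.

\section{First moments and local estimates}\label{sec:local}

We assume (C) throughout this section. We first separate the forms with a small derivative, and then estimate the conditional mean number of the remaining solutions.

\subsection{Steep and flat vectors}

We call $q\ne0$, and also $v=(p,q)$, \emph{steep} if $|q\cdot f'(s)|\ge|q|^{1/2}$, and \emph{flat} otherwise. This distinction goes back to Bernik; see~\cite[Section~1]{BKM}.

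\begin{lemma}[First moment]\label{lem:first}
For every $q\in\Z^n\setminus\{0\}$ and every Borel set $V\subset\R$,
\[
\E\big[\#\{p\in\Z:p+q\cdot f(s)\in V\};\ q\text{ steep}\big]\le(1+C|q|^{-1/2})|V|.
\]
\end{lemma}

\begin{proof}
Let $g:=q\cdot f$. The nonzero members of a finite-dimensional space of analytic functions have a uniformly bounded number of zeros on a compact interval. We may therefore split $[0,1]$ into $O(1)$ intervals on which $g'$ is monotone and does not change sign. In each of them, the points where $q$ is steep form an interval $I$. Let $\psi$ be the absolute value of the derivative of the inverse of $g|_I$, extended by zero outside $g(I)$. The contribution of $I$ is $\int_V\sum_p\psi(y-p)\diff y$. On $g(I)$, the function $\psi$ is monotone, is bounded by $|q|^{-1/2}$, and has integral $|I|$. Hence $\sum_p\psi(y-p)\le|I|+|q|^{-1/2}$. Summing over $I$ completes the proof.
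\end{proof}

\begin{lemma}[Flat vectors]\label{lem:flat}
Almost surely,
\[
\Phi:=\sum_{q\text{ flat}}\frac{1}{|q|^n\|q\cdot f(s)\|}<\infty.
\]
\end{lemma}

\begin{proof}
For an integer $k\ge1$, apply Theorem~\ref{thm:bkm} with $Q=3e^k$, $K=3e^{k/2}$ and $\delta=e^{-nk+k/4}$. The resulting bound $O(e^{-\beta k/4})$ is summable. Hence, almost surely for all large $k$, we have $\|q\cdot f(s)\|\ge\delta$ whenever $q$ is a flat vector of norm at most $e^k$, or a nonzero difference of two such vectors. The corresponding points $q\cdot f(s)$ modulo one are then $\delta$-separated from each other and from zero. The flat vectors with $e^{k-1}<|q|\le e^k$ therefore contribute $O(e^{-nk}k/\delta)=O(ke^{-k/4})$. Each of the finitely many remaining terms is almost surely finite.
\end{proof}

For real $k\ge0$ and an elementary set $D$, define the shell
\[
A_k(D):=\{q\in\R^n:e^{k-1}<|q|\le e^k,\ q/|q|\in D\}.
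\]
We have $\int_{A_k(D)}|q|^{-n}\diff q=\sigma(D)$. If $g(\varrho)=\varrho^{-n}$ or $g(\varrho)=\min\{1/2,u\varrho^{-n}\}$, comparison over unit cubes gives
\begin{equation}\label{eq:riemann}
\sum_{q\in A_k(D)\cap\Z^n}g(|q|)=\int_{A_k(D)}g(|q|)\diff q+O\big(g(e^k)e^{(n-1)k}\big).
\end{equation}
The range $0<|q|\le e^T$ is partitioned by the shells with indices in
\[
\mathcal K_T:=\{T,T-1,T-2,\dots\}\cap[0,\infty).
\]

A \emph{target} is a set $B\subset(0,1]\times\bS$ which is a finite union of products of an interval and an elementary set. We write $m(B)$ for its measure under $\mathrm{d}x\,\sigma(\mathrm{d}\theta)$. Given $u>0$, we call $v$ a \emph{solution in shell $k$} if
\[
q\in A_k(\bS),\qquad\big(u^{-1}|q|^nF_v(s),\,q/|q|\big)\in B.
\]
Let $Z_k$ be the number of steep solutions in shell $k$. A star indicates that only primitive vectors are counted. Lemma~\ref{lem:first} and~\eqref{eq:riemann} give
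\begin{equation}\label{eq:meanZ}
\E[Z_k]\le u\,m(B)+O(ue^{-k/2}).
\end{equation}

\subsection{Regular solutions}

Set $\delta_t:=e^{-(n+1)t}$. Let $\cP_t$ be the partition of $[0,1)$ into dyadic intervals whose common length lies in $(\delta_t/2,\delta_t]$. Let $\cF_t$ be the $\sigma$-field recording which of these intervals contains $s$. These $\sigma$-fields increase with $t$. We write $s_J$ for the left endpoint of $J\in\cP_t$.

Let $R$ be large, and put $r:=C_0\log R$, with $C_0$ to be chosen below. Call $J\in\cP_t$ \emph{good} if $\sys\Lambda_t(s_J)\ge1/R$. For $k\ge2r$, let $\cG_k$ be the event that $s$ lies in a good interval of $\cP_{k-r}$. For $s\in J\in\cP_t$, the lattices $\Lambda_t(s)$ and $\Lambda_t(s_J)$ differ by a bounded unipotent matrix. Hence~\eqref{eq:nondiv} gives
\begin{equation}\label{eq:good}
\Prb(\cG_k^c)=O(R^{-\beta}).
\end{equation}

A solution in shell $k\ge2r$ is \emph{regular} if the interval $J\in\cP_{k-r}$ containing $s$ is good and $|q\cdot f'(s_J)|\ge|q|/R$. Let $X_k$ be the number of regular solutions, and set
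\[
\widetilde X_k:=X_k-\E[X_k\mid\cF_{k-r}],\qquad\widetilde X^*_k:=X^*_k-\E[X^*_k\mid\cF_{k-r}].
\]
For $k<2r$, all these variables are defined to be zero. Counting lattice points outside a set controlled by nondivergence is also the strategy of Beresnevich and Yang~\cite{BY}. Here we need the exact constant, conditionally on $\cF_{k-r}$.

\begin{proposition}[Local estimates]\label{pro:local}
There are constants $C_0,C_1,R_0$ such that the following statements hold for $R\ge R_0$, $0<u\le R$ and $k\ge2r$.
\begin{itemize}
\item[(a)] Regular solutions are steep and satisfy $F_v(s)\le1/2$. As functions of $s$, the variables $X_k$ and $X_k^*$ are step functions bounded by $R^{C_1}$, with at most $R^{C_1}/\delta_k$ discontinuities.
\item[(b)] We have
\begin{align*}
\E[X_k\mid\cF_{k-r}]&=\one_{\cG_k}\big(u\,m(B)+O(u/R)\big),\\
\E[X^*_k\mid\cF_{k-r}]&=\one_{\cG_k}\big(u\,m(B)/\zeta+O(u/R)\big).
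\end{align*}
\item[(c)] We have $0\le Z_k^*-X_k^*\le Z_k-X_k$ and $\E[Z_k-X_k]=O(uR^{-\beta})$.
\item[(d)] If $V$ is a step function of $s$ with $|V|\le1$ and at most $N$ discontinuities, then
\[
|\E[V\widetilde X_k]|+|\E[V\widetilde X^*_k]|=O(uN\delta_{k-r}).
\]
\end{itemize}
\end{proposition}

\begin{proof}
By additivity, we may take $B=I\times D$ with $I$ an interval. Put $t:=k-r$ and $\rho:=e^r=R^{C_0}$, where $C_0\ge3$. Since $t\ge r$, we have $\delta_t\le\rho^{-n-1}$. Fix a good interval $J\in\cP_t$, and set $\xi:=f'(s_J)$ and $\ell:=|J|/\delta_t\in(1/2,1]$. For $v$ with $q\in A_k(D)$ and $|q\cdot\xi|\ge|q|/R$, define
\[
z:=e^{-k}q,\qquad\varphi(\tau):=\rho^{-1}e^{nt}F_v(s_J+\delta_t\tau),\qquad y:=\varphi(0).
\]
Then $z\in A_0(D)$, and $\rho(y,z)$ is the vector of $\Lambda_t(s_J)$ associated with $v$. For $0\le\tau\le\ell$,
\begin{equation}\label{eq:phi}
\varphi'(\tau)=z\cdot f'(s_J+\delta_t\tau)=z\cdot\xi+O(\delta_t)=(1+O(1/\rho))\,z\cdot\xi.
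\end{equation}
Moreover, $v$ is a solution at $s_J+\delta_t\tau$ exactly when
\begin{equation}\label{eq:window}
\varphi(\tau)\in hI,\qquad h:=u|z|^{-n}\rho^{-n-1}=O(R\rho^{-n-1}).
\end{equation}

\emph{Proof of (a).} Equation~\eqref{eq:phi} gives $|q\cdot f'(s)|\ge|q|/(2R)$ on $J$. As $|q|\ge\rho^2/e$, this exceeds $|q|^{1/2}$, and also $u|q|^{-n}\le1/2$. The function $\varphi$ is monotone, so~\eqref{eq:window} defines an interval of values of $\tau$. This interval is empty unless $y=O(1)$. Since $J$ is good, only $O((R\rho)^{n+1})$ vectors contribute. There are at most $2/\delta_k$ intervals $J$, and the claim follows.

\emph{Proof of (b).} Let $I_z^+$ and $I_z^-$ be the interval between $0$ and $\ell z\cdot\xi$, respectively enlarged and shortened by $1/\rho$ at both ends. The range of $\varphi$ has endpoints $y$ and $y+\ell z\cdot\xi+O(\delta_t)$. It therefore contains $hI$ if $-y\in I_z^-$, and misses $hI$ if $-y\notin I_z^+$. Define
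\[
G_\pm(y,z):=\frac{\one\{z\in A_0(D),\ |z\cdot\xi|\ge|z|/R,\ -y\in I_z^\pm\}}{|z|^n\,|z\cdot\xi|}.
\]
By~\eqref{eq:phi}, the length of the interval defined by~\eqref{eq:window} lies between the two quantities
\[
(1\pm C/\rho)\,u|I|\rho^{-n-1}G_\pm(y,z).
\]
The functions $G_\pm$ have bounded support and are $O(R)$. They are $O(R^2)$-Lipschitz on each cell of an arrangement of $O(1)$ hyperplanes. After division by $CR$, they are thus $O(R)$-tame. Since $|\xi|$ is bounded below by (C), we have $\sigma\{\theta:|\theta\cdot\xi|<1/R\}=O(1/R)$. Integrating first in $y$ gives
\[
\int G_\pm=\ell\sigma(D)+O(1/R+R/\rho).
\]
We sum the lengths by Lemma~\ref{lem:count} and divide by $\ell$. This yields
\[
\E[X_k\mid s\in J]=u|I|\sigma(D)+O\big(u/R+uR^C/\rho\big),
\]
with an exponent $C$ depending only on $n$. Choose $C_0\ge C+1$. For primitive vectors, the lemma gives the same estimate with the factor $1/\zeta$.

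\emph{Proof of (c).} By (a), the difference $Z_k-X_k$ counts the steep solutions that are not regular, and $Z_k^*-X_k^*$ counts the primitive ones among them. For the expectation, subtract the estimate given by (b) and~\eqref{eq:good} from~\eqref{eq:meanZ}, and use $e^{-k/2}\le1/R$.

\emph{Proof of (d).} The centred variables have integral zero over each $J\in\cP_{k-r}$. Hence only the at most $N$ intervals with a discontinuity of $V$ in their interior contribute. By (b), each contributes $O(u\delta_{k-r})$.
\end{proof}

\subsection{Absence of clusters}

Proposition~\ref{pro:local}(d) is effective only for shells that are far apart. The next lemma deals with shells at bounded distance.

\begin{lemma}[Clusters are negligible]\label{lem:cluster}
Fix $R\ge R_0$, an integer $L\ge1$ and finitely many targets. Suppose that each $X_j^*$ is either zero or formed with one of these targets, with a common value of $u$. Set
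\[
b_k:=\E\big[X_k^*;\ X_k^*+X_{k-1}^*+\dots+X_{k-L+1}^*\ge2\big].
\]
Then $b_k/u\to0$ as $k\to\infty$ and $u\to0$, uniformly in the choice of targets.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $R$ and $L$. Put $t:=k-r$. For $w=(y,z)$, $w'=(y',z')$ and $\xi\in\R^n$, define
\[
W_\xi(w,w'):=y\,(z'\cdot\xi)-y'\,(z\cdot\xi).
\]
Suppose that the event in the definition of $b_k$ occurs at a point $s_0\in J\in\cP_t$. Then there are two distinct primitive solutions at $s_0$. They are linearly independent, since both have $F_v(s_0)>0$. The associated vectors of $\Lambda_t(s_0)$ have first coordinate $O(u)$ and bounded remaining coordinates.

Let $s\in J$ and $\tau:=(s-s_0)/\delta_t$. By Taylor's formula, the associated vectors $w,w'$ of $\Lambda_t(s)$ satisfy
\[
y=\tau\,z\cdot f'(s)+O(u+\delta_t),\qquad y'=\tau\,z'\cdot f'(s)+O(u+\delta_t).
\]
Their norms are bounded by a constant $K$, and $W_{f'(s)}(w,w')=O(u+\delta_t)$.

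Let $\Omega_\varepsilon$ be the set of pairs $(s,\Lambda)$ such that $\Lambda$ contains linearly independent vectors $w,w'$ of norm at most $K$ with $|W_{f'(s)}(w,w')|\le\varepsilon$. Fix $\varepsilon>0$, and let $k$ be large and $u$ small. We have shown that $(s,\Lambda_t(s))\in\Omega_\varepsilon$ on the whole of every interval $J$ that contributes to $b_k$. Proposition~\ref{pro:local}(b) therefore gives
\begin{equation}\label{eq:bk}
b_k\le Cu\,\Prb\big((s,\Lambda_t(s))\in\Omega_\varepsilon\big).
\end{equation}

The set $\Omega_\varepsilon$ is closed. By Theorem~\ref{thm:shah}, the upper limit of the last probability is at most the product measure of $\Omega_\varepsilon$. Since lattices are discrete, $\Omega_\varepsilon$ decreases to $\Omega_0$ as $\varepsilon\to0$. Finally, fix $\xi\ne0$ and linearly independent $v,v'\in\Z^{n+1}$. The analytic function $g\mapsto W_\xi(gv,gv')$ is not identically zero on the connected group $\mathrm{SL}_{n+1}(\R)$, because this group acts transitively on linearly independent pairs. Its zero set is therefore null. It follows that $\Omega_0$ is null, and~\eqref{eq:bk} proves the lemma.
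\end{proof}

\section{The Poisson limit}\label{sec:poisson}

We now combine the local estimates over all shells. The two error terms below, for nearby and for distant shells, are those familiar from Poisson approximation for dependent events~\cite{AGG}.

\begin{theorem}[Poisson limit for small denominators]\label{thm:poisson}
Let $f$ and $s$ be as in Section~\ref{sec:setting}. Then
\[
(s,\cN_T)\convd(s,\cN),
\]
where $\cN$ is a Poisson point process with the intensity measure $\nu$ in~\eqref{eq:nu}, independent of $s$. In particular, for every $x\ge0$,
\[
\Prb\Big(T\min_{0<|q|\le e^T}|q|^n\|q\cdot f(s)\|>x\Big)\longrightarrow\exp\Big(-\frac{n2^nx}{\zeta(n+1)}\Big).
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:reduction}, we may assume (C). Flat vectors give points with second coordinate at least $T/\Phi$. By Lemma~\ref{lem:flat}, it is enough to consider the process $\cN_T'$ of steep vectors. We use Kallenberg's criterion~\cite[Theorem~4.7]{Kallenberg}. Since $\cN$ is simple, it suffices to prove that
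\begin{equation}\label{eq:kallenberg}
\E[\cN_T'(A)]\longrightarrow\nu(A),\qquad\Prb(\cN_T'(A)=0)\longrightarrow e^{-\nu(A)}
\end{equation}
whenever $A$ is a finite union of products of a time interval, a bounded interval and an elementary set.

Choose $M$ such that the second coordinate is at most $M$ on $A$, and put $u:=M/T$. Fix a large $R$. Discard those $k\in\mathcal K_T$ for which $k<2r$, or for which $[(k-1)/T,k/T]$ contains an endpoint of one of the time intervals. By~\eqref{eq:meanZ}, these shells contribute $O((r+1)u)=o(1)$ points to $A$ on average. For every other $k$, the points of shell $k$ in $A$ are counted by $Z_k^*$, formed with a target $B_k$ from a fixed finite list. Set $\mu_k:=u\,m(B_k)/\zeta$. For discarded or negative $k$, set $X_k^*:=0$ and $\mu_k:=0$. Then $\mu_k=O(u)$ and $\sum_k\mu_k\to\nu(A)$. Proposition~\ref{pro:local}(b),(c) and~\eqref{eq:good} give
\begin{equation}\label{eq:approx}
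\E\Big|\cN_T'(A)-\sum_kX_k^*\Big|+\Big|\sum_k\E[X_k^*]-\nu(A)\Big|\le CR^{-\beta}+o(1).
\end{equation}
Letting $R\to\infty$ proves the first limit in~\eqref{eq:kallenberg}.

For the second, let $V_k$ be the indicator that $X_j^*=0$ for all $j\le k$, and set $\pi_k:=\E[V_k]$. Fix an integer $L\ge1$, and let $k$ be a retained index. We have $\pi_{k-1}-\pi_k=\E[V_{k-1};X_k^*\ge1]$. Furthermore,
\[
0\le V_{k-L}X_k^*-V_{k-1}\one\{X_k^*\ge1\}\le X_k^*\,\one\{X_k^*+\dots+X_{k-L+1}^*\ge2\}.
\]
Hence, with $b_k$ as in Lemma~\ref{lem:cluster},
\[
\pi_{k-1}-\pi_k=\E[V_{k-L}X_k^*]+O(b_k).
\]
By Proposition~\ref{pro:local}(a), the function $V_{k-L}$ has $O(R^{C_1}/\delta_{k-L})$ discontinuities. Part (d) gives $\E[V_{k-L}\widetilde X_k^*]=O(uR^Ce^{-L})$. Part (b) and~\eqref{eq:good} give
\[
\E\big[V_{k-L}\,\E[X_k^*\mid\cF_{k-r}]\big]=\mu_k\pi_{k-L}+O(uR^{-\beta}).
\]
Also, $0\le\pi_{k-L}-\pi_{k-1}\le\sum_{k-L<j<k}\E[X_j^*]=O(Lu)$. Combining these estimates yields
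\[
\pi_k=(1-\mu_k)\pi_{k-1}+O\big(b_k+uR^{-\beta}+uR^Ce^{-L}+Lu^2\big).
\]
This holds trivially for discarded indices. For large $T$ we have $0\le\mu_k\le1$, so iteration gives
\[
\Big|\pi_T-\prod_k(1-\mu_k)\Big|=O\Big(\sum_kb_k+R^{-\beta}+R^Ce^{-L}+L/T\Big).
\]
The product tends to $e^{-\nu(A)}$. Lemma~\ref{lem:cluster} and the bound $b_k\le\E[X_k^*]=O(u)$ imply that $\sum_kb_k\to0$. We let first $T\to\infty$, then $L\to\infty$, and finally $R\to\infty$. Together with~\eqref{eq:approx}, this proves~\eqref{eq:kallenberg}.

For the last assertion, dividing $v$ by an integer $j\ge2$ divides $|q|^n|F_v(s)|$ by $j^{n+1}$. The minimum is therefore attained at a primitive vector, and it is almost surely positive. After multiplication by $T$, it is the smallest second coordinate in $\cN_T$. Since $\nu([0,1]\times[0,x]\times\bS)=\omega x/\zeta$, the claim follows.
\end{proof}

\section{Sums of reciprocals}\label{sec:stable}

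Theorem~\ref{thm:poisson} describes the terms of $\cS_T$ that are of order $T$. The smaller terms add up to order $T^2$, and we need their sum to precision $o(T)$. This requires a counting estimate that is uniform in $u$.

\subsection{A uniform counting estimate}

Assume (C) and fix an elementary set $D$. For $u>0$, let $N_T(u)$ be the number of steep vectors $v$ with
\[
0<|q|\le e^T,\qquad q/|q|\in D,\qquad0<F_v(s)\le\min\{1/2,u|q|^{-n}\}.
\]
Let $\mu_T(u)$ be the sum of $\min\{1/2,u|q|^{-n}\}$ over the same range of $q$, whether steep or flat.

\begin{proposition}[Counting with a power saving]\label{pro:count}
There are $c,C>0$ such that, for all $T\ge1$ and $u\ge1/T$,
\[
\E|N_T(u)-\mu_T(u)|\le C(uT)^{1-c}.
\]
\end{proposition}

\begin{proof}
We use the identity
\begin{equation}\label{eq:onesided}
\E|N-\mu|=\E[N]-\mu+2\E[(\mu-N)_+].
\end{equation}
Lemma~\ref{lem:first} bounds the mean from above, so only lower bounds for the counts are needed. Put $R:=(uT)^{c_1}$, where $c_1\in(0,1/2]$ is a small constant.

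\emph{The case $u\le R$.} If $R<R_0$, then $uT$ is bounded and the claim follows from Lemma~\ref{lem:first}. Otherwise, use the target $B=(0,1]\times D$. By Proposition~\ref{pro:local}(a), we have $N_T(u)\ge\sum_{k\in\mathcal K_T}X_k$.

For $l\ge k\ge2r$, the variable $\E[X_k\mid\cF_{k-r}]$ is $\cF_{l-r}$-measurable. Proposition~\ref{pro:local}(a),(d) therefore gives
\[
|\E[\widetilde X_k\widetilde X_l]|=|\E[X_k\widetilde X_l]|=O\big(uR^{2C_1}\delta_{l-r}/\delta_k\big)=O\big(uR^{C_2}e^{-(l-k)}\big),
\]
with $C_2:=2C_1+(n+1)C_0$. Hence $\sum_k\widetilde X_k$ has second moment $O(R^{C_2}uT)$. Part (b) and~\eqref{eq:good} now yield
\[
\E\Big|\sum_kX_k-\sigma(D)uT\Big|=O\big((R^{C_2}uT)^{1/2}+uTR^{-\beta}+u\log R\big).
\]
The last term accounts for the shells with $k<2r$. By~\eqref{eq:riemann} and Lemma~\ref{lem:first},
\[
\mu_T(u)=\sigma(D)uT+O(u\log(2+u)),\qquad\E[N_T(u)]\le\mu_T(u)+O(u).
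\]
Choose $c_1\le1/(2C_2)$. Since $u\le R$, all these errors are $O((uT)^{1-c})$, and~\eqref{eq:onesided} applies.

\emph{The case $u>R$.} Here $u>1$. Let $N^{(k)}$ and $\mu^{(k)}$ be the contributions of shell $k$. Neither changes if we replace $u$ by $w:=\min\{u,e^{nk}\}\ge1$. We have $\mu^{(k)}=O(w)$ and $e^{-k}\le w^{-1/n}$. We claim that
\begin{equation}\label{eq:shell}
\E|N^{(k)}-\mu^{(k)}|=O(w^{1-c}).
\end{equation}
Lemma~\ref{lem:first} gives $\E[N^{(k)}]\le\mu^{(k)}+O(w^{1-1/(2n)})$. In particular, we may assume that $w$ is large.

Put $\rho:=w^{1/(n+1)}$, $t:=k-\log\rho\ge0$ and $R':=w^{c_2}$, with $c_2>0$ small. Write the vectors of $\Lambda_t(s)$ as $\rho(y,z)$, so that $z=e^{-k}q$ and $F_v(s)=we^{-nk}y$. Consider the region
\[
z\in A_0(D),\qquad|z\cdot f'(s)|\ge|z|/R',\qquad0<y\le\min\{e^{nk}/(2w),|z|^{-n}\}.
\]
Every vector in this region is counted by $N^{(k)}$. Indeed, it is steep because $R'\le|q|^{1/2}$ when $c_2<1/(2n)$ and $w$ is large. The indicator of the region is $O(1)$-tame. By~\eqref{eq:riemann}, its volume multiplied by $w$ is $\mu^{(k)}+O(w/R'+we^{-k})$. If $\sys\Lambda_t(s)\ge1/R'$, Lemma~\ref{lem:count} gives
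\[
N^{(k)}\ge\mu^{(k)}-O\big(w/R'+we^{-k}+(R')^Cw^{n/(n+1)}\big).
\]
For small $c_2$, this error is $O(w^{1-c})$. By~\eqref{eq:nondiv}, the complementary event has probability $O(w^{-\beta c_2})$. Thus $\E[(\mu^{(k)}-N^{(k)})_+]=O(w^{1-c})$, and~\eqref{eq:onesided} proves~\eqref{eq:shell}.

Summing over $k$ gives the bound $O(Tu^{1-c})$. As $u>(uT)^{c_1}$, this is $O((uT)^{1-cc_1})$.
\end{proof}

\subsection{Stable and Cauchy limits}

The limit is built from the points of $\cN$. The term involving $\zeta'$ comes from the integer multiples of the primitive solutions.

\begin{theorem}[Sums of reciprocals]\label{thm:stable}
Let $f$ and $s$ be as in Section~\ref{sec:setting}, and let $Y$ be as in~\eqref{eq:Y}. The sums in~\eqref{eq:defS} satisfy
\[
\frac{\cS_T}{2\omega T}-\frac{nT}{2}-\log T\convd Y+\log\frac{\omega}{2\zeta}+(n+1)\frac{\zeta'}{\zeta}
\]
and
\[
\frac{\widetilde{\cS}_T}{\pi\omega T}\convd\mathcal C,
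\]
where $\mathcal C$ has density $1/(\pi(1+x^2))$. Both limits are asymptotically independent of $s$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:reduction}, we may assume (C). For an elementary set $D$ with $\sigma(D)>0$, define
\[
\cS_T(D):=\sum_{\substack{0<|q|\le e^T,\ q/|q|\in D\\0<F_v(s)\le1/2}}\frac{1}{a_v},\qquad a_v:=|q|^nF_v(s).
\]
Let $D_\pm:=\{\theta\in\bS:\pm\theta_1>0\}$. Pairing $q$ with $-q$ gives, almost surely,
\begin{equation}\label{eq:pairing}
\cS_T=2\cS_T(\bS),\qquad\widetilde{\cS}_T=2\big(\cS_T(D_+)-\cS_T(D_-)\big).
\end{equation}
The flat vectors contribute at most $\Phi$, which is negligible by Lemma~\ref{lem:flat}. Fix $M\ge1$ and let $T\ge2M$. For the steep vectors, we use
\[
\frac1{a_v}=\int_{M/T}^\infty\one\{a_v\le u\}\frac{\mathrm{d}u}{u^2}+\Big(\frac1{a_v}-\frac TM\Big)_+.
\]

The first terms add up to $\int_{M/T}^\infty N_T(u)u^{-2}\diff u$. Proposition~\ref{pro:count} gives
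\begin{equation}\label{eq:bulkerror}
\E\Big|\int_{M/T}^\infty\big(N_T(u)-\mu_T(u)\big)\frac{\mathrm{d}u}{u^2}\Big|=O(TM^{-c}).
\end{equation}
For the deterministic part, direct integration and comparison of the sum with an integral give
\begin{align}
\int_{M/T}^\infty\mu_T(u)\frac{\mathrm{d}u}{u^2}
&=\sum_{\substack{0<|q|\le e^T\\q/|q|\in D}}\frac{1}{|q|^n}\Big(1+\log\frac{T|q|^n}{2M}\Big)\notag\\
&=\sigma(D)\,T\Big(\frac{nT}{2}+\log\frac{T}{2M}+1+o(1)\Big).\label{eq:bulk}
\end{align}

We turn to the second terms, which vanish unless $Ta_v<M$. With probability tending to one, every vector with $0<Ta_v<M$ is steep. Such a vector also satisfies $F_v(s)\le1/2$. Write it as $j$ times a primitive vector, and let $(t,x,\theta)$ be the corresponding point of $\cN_T$. Then $Ta_v=j^{n+1}x$, and the restriction $|q|\le e^T$ reads $\log j\le T(1-t)$. The process $\cN$ has finitely many points with $x\le M$, and almost surely these satisfy $x>0$, $t<1$ and $\theta\notin\partial D$. By Theorem~\ref{thm:poisson}, the restriction on $j$ is therefore void with probability tending to one. The sum of the second terms, divided by $T$, converges in distribution to
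\[
\Psi_M(D):=\sum_i\sum_{j\ge1}\Big(\frac{1}{j^{n+1}x_i}-\frac1M\Big)_+.
\]
Here $(x_i)$ are the second coordinates of the points of $\cN$ with $\theta\in D$. They form a Poisson process of rate $\lambda:=\sigma(D)/\zeta$.

It remains to let $M\to\infty$. Define $g(y):=\one\{y\le1\}\sum_{j\ge1}\min\{j^{-n-1}/y,1\}$. Then
\[
\Psi_M(D)=\sum_{x_i\le M}\frac{\zeta}{x_i}-\frac1M\sum_ig(x_i/M).
\]
We have $\int_0^1g=\zeta-(n+1)\zeta'$. Moreover, $g(y)=O(y^{-1/(n+1)})$ is square integrable. The subtracted term thus has mean $\lambda\int_0^1g$ and variance $O(1/M)$. Apply~\eqref{eq:Y} to the points $\lambda x_i$, and call the resulting variable $Y_D$. We obtain, in probability,
\begin{equation}\label{eq:Psi}
\frac{\Psi_M(D)}{\sigma(D)}-\log M\longrightarrow Y_D+\log\lambda-1+(n+1)\frac{\zeta'}{\zeta}.
\end{equation}

Combine~\eqref{eq:bulkerror}, \eqref{eq:bulk} and~\eqref{eq:Psi}, letting first $T\to\infty$ and then $M\to\infty$. By~\cite[Theorem~3.2]{Billingsley},
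\[
\frac{\cS_T(D)}{\sigma(D)T}-\frac{nT}{2}-\log T\convd Y_D+\log\frac{\sigma(D)}{2\zeta}+(n+1)\frac{\zeta'}{\zeta}.
\]
Taking $D=\bS$ in~\eqref{eq:pairing} proves the first assertion. The same argument applies jointly to $D_+$ and $D_-$. These sets are disjoint and have measure $\omega/2$, so $Y_{D_+}$ and $Y_{D_-}$ are independent and the centring terms cancel. Hence $\widetilde{\cS}_T/(\omega T)\convd Y_{D_+}-Y_{D_-}$. By~\eqref{eq:Y}, this difference has characteristic function $e^{-\pi|t|}$, which proves the second assertion.
\end{proof}

\section{Applications to polynomials and algebraic numbers}\label{sec:mahler}

Throughout this section, $f(s)=(s,s^2,\dots,s^n)$. We identify $v$ with the polynomial $P=F_v$, whose height is $H(P):=\max\{|p|,|q|\}$. The height of an algebraic number is that of its minimal polynomial over $\Z$. Set
\[
\mathcal B_s:=\{q\in[-1,1]^n:|q\cdot f(s)|\le1\}
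\]
and
\begin{equation}\label{eq:rates}
\kappa_n(s):=\frac{n}{\zeta(n+1)}\vol(\mathcal B_s),\qquad
\chi_n(s):=\frac{n+1}{\zeta(n+1)}\int_{\mathcal B_s}|q\cdot f'(s)|\diff q.
\end{equation}
The following theorem is the distributional counterpart of the zero--one laws of Bernik~\cite{Bernik} and Beresnevich~\cite{Beresnevich}.

\begin{theorem}[Limit laws in Mahler's problem]\label{thm:mahler}
Let $n\ge2$, and let $s$ be a real random variable with a density. For every $y\ge0$, as $Q\to\infty$,
\begin{align}
\Prb\Big(\min_PH(P)^n|P(s)|>\frac{y}{\log Q}\Big)&\longrightarrow\E\big[e^{-y\kappa_n(s)}\big],\label{eq:poly}\\
\Prb\Big(\min_\alpha H(\alpha)^{n+1}|s-\alpha|>\frac{y}{\log Q}\Big)&\longrightarrow\E\big[e^{-y\chi_n(s)}\big].\label{eq:alg}
\end{align}
The minima run over nonzero integer polynomials and over complex algebraic numbers, in both cases of degree at most $n$ and height at most $Q$. With probability tending to one, the second minimum is attained at a real algebraic number of degree exactly $n$.
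\end{theorem}

\begin{proof}
We may assume that $s$ is bounded. Put $T:=\log Q$ and $h(\theta):=\max\{1,|\theta\cdot f(s)|\}$, and fix a large $M$. A point $(t,x,\theta)$ of $\cN_T$ with $x\le M$ comes from a primitive polynomial with $0<P(s)\le M/T$. Hence
\begin{equation}\label{eq:height}
H(P)=\big(h(\theta)+O(1/T)\big)|q|.
\end{equation}
Almost surely, the finitely many points of $\cN$ with $x\le M$ satisfy $0<t<1$, $\theta_n\ne0$ and $\theta\cdot f'(s)\ne0$. By Theorem~\ref{thm:poisson}, with probability tending to one, all points of $\cN_T$ with $x\le M$ therefore satisfy
\begin{equation}\label{eq:generic}
|q|\ge T,\qquad H(P)\le Q,\qquad q_n\ne0,\qquad|P'(s)|\ge T^{-1/2}|q|.
\end{equation}

We first prove~\eqref{eq:poly}. The minimum is attained at a primitive polynomial, whose sign we choose so that $P(s)>0$. If $TH(P)^nP(s)\le y<T$, then $P$ is not constant and gives a point of $\cN_T$ with $x\le y$. By~\eqref{eq:height} and~\eqref{eq:generic}, the rescaled minimum converges in distribution to the minimum of $xh(\theta)^n$ over $\cN$. Given $s$, this variable is exponential with rate $\zeta^{-1}\int h^{-n}\diff\sigma$. Since $\mathcal B_s=\{\varrho\theta:0\le\varrho\le1/h(\theta)\}$, the rate equals $\kappa_n(s)$.

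For~\eqref{eq:alg}, we check that the polynomials above are irreducible with probability tending to one. By Sprind\v{z}uk's theorem~\cite{Sprindzuk}, for almost every $s$ there is $c(s)>0$ such that
\[
|P_1(s)|\ge c(s)H(P_1)^{-n+1/2}
\]
for every nonzero integer polynomial $P_1$ of degree at most $n-1$. If $P=P_1P_2$ with nonconstant factors, then $H(P_1)H(P_2)=O(H(P))$. Together with~\eqref{eq:height}, this gives $x=T|q|^nP(s)\ge c'(s)T$ for some $c'(s)>0$. For large $T$, this contradicts $x\le M$.

Next, let $P$ satisfy~\eqref{eq:generic}. On the complex disc $|z-s|\le|q|^{-2}$,
\[
P(z)=P(s)+\big(P'(s)+O(|q|^{-1})\big)(z-s).
\]
On the boundary of the disc, the term $P'(s)(z-s)$ has modulus at least $T^{-1/2}|q|^{-1}$ and dominates the others. By Rouch\'e's theorem, $P$ has exactly one root $\alpha$ in the disc. This root is real, and $|s-\alpha|=(1+o(1))P(s)/|P'(s)|$. If $P$ is irreducible, then $\alpha$ has degree $n$ and height $H(P)$. It follows that
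\begin{equation}\label{eq:root}
TH(\alpha)^{n+1}|s-\alpha|=(1+o(1))\frac{x\,h(\theta)^{n+1}}{|\theta\cdot f'(s)|}.
\end{equation}

Conversely, suppose that $\alpha$ has degree at most $n$, height at most $Q$, and $TH(\alpha)^{n+1}|s-\alpha|\le y<T$. Its minimal polynomial satisfies $|P(s)|=O(H(P)|s-\alpha|)$. It therefore gives a point of $\cN_T$ with $x\le Cy$, and $\alpha$ lies in the above disc. Taking $M\ge Cy$, we see that all such $\alpha$ are accounted for by~\eqref{eq:root}.

The rescaled minimum thus converges in distribution to the minimum of $xh(\theta)^{n+1}/|\theta\cdot f'(s)|$ over $\cN$. Given $s$, this variable is exponential with rate
\[
\frac1\zeta\int_\bS\frac{|\theta\cdot f'(s)|}{h(\theta)^{n+1}}\,\sigma(\mathrm{d}\theta)=\chi_n(s).
\]
This proves~\eqref{eq:alg}. Since $\chi_n(s)>0$, the rescaled minimum is tight, and the last assertion follows as well.
\end{proof}

\begin{example}[Quadratic approximation]
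Suppose that $|s|\le1/2$. Then $\mathcal B_s=[-1,1]^n$, and $\kappa_n(s)=n2^n/\zeta(n+1)$ is constant. For $n=2$, the identity $\int_{-1}^1|q_1+a|\diff q_1=1+a^2$, valid for $|a|\le1$, gives
\[
\kappa_2(s)=\frac{8}{\zeta(3)},\qquad\chi_2(s)=\frac{6+8s^2}{\zeta(3)}.
\]
Hence the smallest value of $H(P)^2|P(s)|\log Q$ is asymptotically exponential with mean $\zeta(3)/8$, for every density of $s$ on this interval. The limit law for approximation by quadratic numbers does depend on that density.
\end{example}

\end{document}
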